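\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[mathscr]{euscript}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathscr{Q}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
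\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\GM}{\nabla^{\mathrm{GM}}}
\newcommand{\uc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title[Hodge integrals from refined topological recursion]{Hodge integrals from refined topological recursion: plane curves of any degree and genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free energies of the refined topological recursion are intersection numbers on the moduli space of stable curves. The result holds for smooth plane curves $P(x,y)=0$ of any degree and genus whose leading weighted homogeneous part is non-degenerate. The integrand is the product of the triple Hodge class $\Lambda(1)\Lambda(\beta-1)\Lambda(\beta^{-1}-1)$ with a cohomological field theory which is built from the critical points of $P$ and is independent of the refinement parameter $\beta$. The formula does not involve the projection to the $x$-axis, so the refined free energies are invariant under the exchange of $x$ and $y$. The unrefined and Nekrasov-Shatashvili limits are the integrals of a single class against the total and the top Chern class of the Hodge bundle.
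\end{abstract}

\maketitle
\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

The purpose of this paper is to identify the free energies of the \emph{refined} topological recursion with intersection numbers on $\Mb_g$. In the unrefined theory such a formula is obtained one ramification point at a time. The refined recursion of Kidwai-Osuga \cite{KO23} cannot be localised in this way, because it couples distinct sheets of the spectral curve. We show that a local formula exists nonetheless. It is supported away from the spectral curve $P=0$, at the critical points of the polynomial $P$. There are two steps.
\begin{enumerate}
\item We attach two objects to $P$: the refined recursion, which we extend to arbitrary degree using the $\cW$-algebra of $\mathfrak{gl}_N$, and a cohomological field theory defined by the integrals of $P^{1/z}$.
\item We prove that the two sets of invariants transform in the same way under a change of homology basis, and have the same pole when the curve acquires a node. Homogeneity then forces them to agree.
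\end{enumerate}

\subsection{Background and motivation}

\subsubsection{Topological recursion and intersection theory}
The Eynard-Orantin recursion \cite{EO07} attaches multidifferentials $\omega_{g,n}$ and free energies $F_g$ to a spectral curve. By \cite{Ey14,DOSS}, these are integrals of a semisimple cohomological field theory (CohFT) with one idempotent for each ramification point of $x$. This fact underlies many applications of the recursion to enumerative geometry. It does not explain the expected symmetry of $F_g$ under $(x,y)\mapsto(y,-x)$, a delicate property which in general requires correction terms \cite{EO13,Ho25}.

\subsubsection{Refinement}
Building on Chekhov-Eynard's solution of $\beta$-ensembles \cite{CE06}, Kidwai and Osuga defined the refined recursion for curves of degree two and genus zero \cite{KO23}, and Osuga extended it to hyperelliptic curves \cite{Os24a}. It depends on $\Q=\beta^{1/2}-\beta^{-1/2}$. In \cite{KO23} they ask for an enumerative meaning of the invariants, for an extension to higher degree, and for a link between the unrefined limit $\Q=0$ and the Nekrasov-Shatashvili limit $\Q\to\infty$. The loss of locality, and with it of Airy structures, is singled out in \cite{Os24a} as a major open problem.

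Certain genus zero curves of degree two are now known to count non-oriented maps and coverings \cite{CDO24b}, and lattice points in moduli spaces of Klein surfaces \cite{CGGO}. The latter paper leaves open an interpretation by intersection theory. As far as we know, no formula of Eynard's type and no $x$-$y$ symmetry have appeared for the refined recursion.

\subsubsection{Related work}
The closest work to ours is the refined Gromov-Witten theory of Brini-Schuler \cite{BS24}, which on the A-model side leads to Hodge insertions and to mirror superpotentials with logarithmic terms. This suggested the shape of our formula. Our CohFT is also a relative of Dubrovin's almost dual Frobenius manifold and its twisted periods \cite{Du04}.

The idea of fixing amplitudes by their behaviour under changes of basis \cite{ABK,EMO} and a ``gap'' at nodal curves comes from physics; see \cite{HK10,KW11} for the refined case and \cite{AD26} for recent work on elliptic curves. For the unrefined recursion the gap is proved in \cite{IILZ,FCCZ}, and it is approached through the $x$-$y$ swap in \cite{XY26}.

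\subsection{Main results}
Give $x,y$ the weights $1/M,1/N$, where $M,N\geq2$. We say that $P\in\C[x,y]$ is \emph{of type $(M,N)$} if
\begin{equation}\label{eq:type}
P=P_\infty+(\text{terms of weight}<1),
\end{equation}
where $P_\infty$ is homogeneous of weight $1$, monic in $y$, and $P_\infty(1,y)$ has $N$ distinct non-zero roots. Examples are $y^2-Q(x)$ for any polynomial $Q$ of degree $M$, all lower order deformations of $y^N-x^M$, and the general plane curve of any degree.

In Section \ref{sec:RTR} we define $\omega_{g,n}$ and $F_g$, $g\in\frac12\Z_{\geq0}$, for a smooth curve of this type with a symplectic basis of cycles $(\cA_i,\cB_i)$. They are those of \cite{EO07} when $\beta=1$, and they solve the loop equations of \cite{KO23,Os24a} when $N=2$. In Section \ref{sec:CohFT} we define a CohFT $\Omega$ of rank $(M-1)(N-1)$ with distinguished vectors $e_i$. It is an explicit sum over stable graphs whose vertices are labelled by the critical points of $P$, and it does not depend on $\beta$. Let $\Lambda(s)=1+s\lambda_1+\dots+s^g\lambda_g$ be the Chern polynomial of the Hodge bundle, and put
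\begin{equation}
\Lambda_\beta:=\Lambda(1)\,\Lambda(\beta-1)\,\Lambda(\beta^{-1}-1).
\end{equation}

\begin{theorem}\label{thm:main}
Let $P$ be of type $(M,N)\neq(2,2)$, with smooth zero set and non-degenerate critical points, and let $\beta\in\C^*$. For integer $g$ we have
\begin{align}
F_g&=\int_{\Mb_g}\Lambda_\beta\,\Omega_{g,0}&&(g\geq2),\label{eq:main0}\\
\oint_{\cB_{i_1}}\!\!\cdots\oint_{\cB_{i_n}}\omega_{g,n}&=\int_{\Mb_{g,n}}\Lambda_\beta\,\Omega_{g,n}(e_{i_1},\dots,e_{i_n})&&(n\geq1,\ 2g-2+n>0).\label{eq:mainn}
\end{align}
For $g\notin\Z$ and $2g-2+n>0$ the left hand sides vanish.
\end{theorem}

Both sides extend holomorphically to polynomials with degenerate critical points. The right hand side uses the function $P$ and the form $dx\wedge dy$, but no projection. This gives the following.

\begin{corollary}[Symplectic invariance]\label{cor:swap}
Let $P$ be of type $(M,N)\neq(2,2)$ with smooth zero set, and let $P^\vee$ be the multiple of $P(-y,x)$ which is monic in $y$. With corresponding cycles, $F_g(P)=F_g(P^\vee)$ for all $g>1$ and all $\beta$.
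\end{corollary}

Here $F_g(P)$ is computed from the $\cW$-algebra of $\mathfrak{gl}_N$ and $F_g(P^\vee)$ from that of $\mathfrak{gl}_M$. The theorem also relates the two limits of the recursion.

\begin{corollary}\label{cor:limits}
For integer $g\geq2$, $F_g$ is a polynomial in $\Q^2$ of degree at most $g$, and
\begin{equation}
F_g\big|_{\Q=0}=\int_{\Mb_g}(1+\lambda_1+\dots+\lambda_g)\,\Omega_{g,0},\qquad [\Q^{2g}]\,F_g=\int_{\Mb_g}\lambda_g\,\Omega_{g,0}.
\end{equation}
\end{corollary}

Even at $\Q=0$ this differs from the formula of \cite{Ey14,DOSS}, whose CohFT has rank $M(N-1)$.

\subsection{Comments and open problems}
\begin{itemize}[leftmargin=*]
\item By Mumford's formula \cite{Mu83}, $\Lambda_\beta\Omega$ is again a semisimple CohFT. Hence, by \cite{Ey14,DOSS}, the refined $F_g$ is the free energy of the \emph{unrefined} recursion on an auxiliary local spectral curve, and so comes from an ordinary Airy structure.
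\item The theorem concerns free energies and periods. We do not obtain a formula for the multidifferentials themselves, so the question of \cite{KO23} about the Airy curve is not answered here.
\item We set the extra parameters $\boldsymbol\mu,\boldsymbol\kappa$ of \cite{KO23,Os24a} to zero. We do not treat singular curves, poles at finite $x$, or mirror curves in $(\C^*)^2$. An extension to mirror curves would allow a direct comparison with \cite{BS24}.
\end{itemize}

\section{Refined topological recursion}\label{sec:RTR}

\subsubsection*{Notation}
Fix $P_\infty$ and put $w=1/M+1/N$. Let $\cT$ be the affine space of polynomials \eqref{eq:type}. The coefficient of a monomial of weight $d$ is given weight $1-d>0$. Let $\cD\subset\cT$ be the locus where $\Sigma=\{P=0\}\subset\C^2$ is singular. For $P\notin\cD$ let $\overline\Sigma$ be the smooth compactification, $\tilde g$ its genus, and $\cR=\{P=P_y=0\}$.

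Write $\rho_f=-f\,dx/P_y$, and let $\cC$ be the space of polynomials of weight $<1-w$. Then $f\mapsto\rho_f$ identifies $\cC$ with the holomorphic differentials on $\overline\Sigma$. Thus $\tilde g\geq1$ unless $M=N=2$, a case which we exclude except for the auxiliary use of the Weber curve. A \emph{marking} is a symplectic basis $(\cA_i,\cB_i)$ of $H_1(\overline\Sigma,\Z)$, represented in $\Sigma\setminus\cR$. We write $B$ for the $\cA$-normalised fundamental bidifferential. The periods $a_i=\frac1{2\pi\ii}\oint_{\cA_i}y\,dx$ are local coordinates on each \emph{slice} $P+\cC$. We put $\partial_i=\partial/\partial a_i$, at fixed $x$, and $P_i=\partial_iP\in\cC$. Thus $\rho_{P_i}=\partial_iy\,dx$.

\subsubsection*{Nodal curves}
The pairs $(P,c)$ with $P(c)=dP(c)=0$ form an affine bundle over $\C^2$, so $\cD$ is irreducible. A general $P_0\in\cD$ has non-degenerate critical points $c_s$ with distinct critical values $u_s$, where $u_1=0$, and exactly two roots in $y$ coincide above $x(c_1)$. Its zero set is irreducible, since by the weighted B\'ezout theorem two factors would meet at least twice. Near $P_0$ we use an \emph{adapted} marking: $\cA_1$ is the vanishing cycle, and only $\cB_1$ passes through the neck. Then $t:=a_1$ is a local equation of $\cD$, and $u_1^2\sim-t^2\Hess P(c_1)$, where $\Hess P=P_{xx}P_{yy}-P_{xy}^2$. The $a_i$ remain coordinates on the slices at $P_0$, because a form $\rho_f$, $f\in\cC$, with no $\cA$-periods is holomorphic on the normalisation and so vanishes.

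\subsection{Correlators of the $\cW$-algebra}
It is known that higher degree loop equations should come from the quantum Miura transformation; see for instance \cite{BBCC,CDO24a}. Put $\epsilon=\Q\hbar$. Let $\cH=\C[\partial^kJ_i][\hbar]$ be the Heisenberg vertex algebra with $J_i(x)J_j(x')\sim\hbar^2\delta_{ij}/(x-x')^2$, $1\leq i,j\leq N$. It is graded by \emph{degree}, with $J_i,\hbar,\partial$ of degrees $1,1,0$, and by \emph{weight}, with $J_i,\hbar,\partial$ of weights $1/N,w,-1/M$. The coefficient of $x^j$ in a field of weight $d$ is a \emph{mode} of weight $d-j/M$. Define
\begin{equation}\label{eq:miura}
(\epsilon\partial-J_N)\cdots(\epsilon\partial-J_1)=\sum_{k=0}^NU_k\,(\epsilon\partial)^{N-k},\qquad \mathbf U(x,y)=\sum_{k=0}^NU_k(x)\,y^{N-k}.
\end{equation}
For $\alpha=x^jy^{N-k}$ with $k\geq1$, let $U_\alpha$ be the coefficient of $\alpha$ in $\mathbf U$. Order the modes $U_\alpha$ with $j\geq0$ so that weights increase from left to right. The ordered monomials in them, applied to $1$, are a basis of a vertex subalgebra $\cW$ \cite{FL88,AM17}. This holds over $\C[\hbar]$, and $\cW\cap\hbar\cH=\hbar\cW$, since these monomials are independent modulo $\hbar$. Thus $\sA=\cW/\hbar\cW$ is a polynomial ring in generators $\bar U_\alpha$, and ordering monomials gives a linear isomorphism $\sm:\sA[\hbar]\to\cW$.

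Let $c_\alpha$ be the coefficient of $\alpha$ in $P^\hbar:=P+\frac\epsilon2P_{xy}$. Define $\ell:\cW\to\C[\cT][\hbar]$ by applying $\sm^{-1}$ and setting $\bar U_\alpha=c_\alpha$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:ward}
If $Z$ is a mode of weight $\leq w$ of a field in $\cW$, then $\ell(ZX)=\ell(Z1)\,\ell(X)$ for all $X\in\cW$.
\end{lemma}

For $X_j\in\cW$ put $\uc{X_1(x_1)\cdots X_n(x_n)}=\ell(X_1(x_1)\cdots X_n(x_n)1)$. Since $\ell$ kills vectors of negative weight, this is a rational function with finite poles only at $x_i=x_j$. We now extend it to the fields $J_i$.

Call a linear map $\sum\hbar^kD_k$ between commutative algebras \emph{differential} if $D_0$ is a homomorphism and $D_k$ is a differential operator of order $\leq k$ for the module structure given by $D_0$. This property is stable under composition, tensor products and inversion. The algebra $\sA'=\C[\partial^kJ_i,(J_i-J_j)^{-1}]$ is \'etale over $\sA$. Therefore \emph{a differential operator from $\sA^{\otimes n}$ to an $\sA'^{\otimes n}$-module extends uniquely to $\sA'^{\otimes n}$}.

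By Wick's theorem, $\sm$ is differential: each contraction costs $\hbar^2$ and involves two factors, and each $\epsilon$ costs $\hbar$ and involves one. So $\sm$ extends to a linear automorphism of the $\hbar$-adic vertex algebra $\cH'=\sA'[[\hbar]]$. For the same reason the product of $n$ fields is differential. Hence $\uc{\cdots}$ is a differential map of $\sm^{-1}X_1\otimes\dots\otimes\sm^{-1}X_n$. Let $\mathbf p=(x;y_1,\dots,y_N)$ denote a point $x$ with an ordering of the roots of $P(x,\cdot)$, assumed distinct. Unique extension defines $\uc{X_1(\mathbf p_1)\cdots X_n(\mathbf p_n)}$ for all $X_j\in\cH'$, as a series in $\hbar$ with algebraic coefficients. Below, $X$ inside a correlator stands for any product of fields.

\begin{proposition}\label{prop:corr}
These correlators have the following properties.
\begin{enumerate}[label=\rm(C\arabic*)]
\item They are symmetric, and compatible with $\partial$ and with operator products in $\cH'$.
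\item Permuting the roots in $\mathbf p$ by $s\in\mathfrak S_N$ amounts to applying the map $Y\mapsto Y^s=\sm\, s\,\sm^{-1}Y$, which is a graded automorphism of the vertex algebra $\cH'$.
\item Fix a block of consecutive factors in \eqref{eq:miura}. Let $Y$ be a coefficient of their product, or a field $J_j$ outside the block. Then $\uc{Y(\mathbf p)X}$ does not depend on the order of the roots in the block, and it stays holomorphic in $(x,P)$ when only these roots collide.
\item If $Y$ has weight $d$, then as $x\to\infty$,
\[
\uc{Y(\mathbf p)X}=O(x^{Md}),\qquad \uc{Y(\mathbf p)X}-\uc{Y(\mathbf p)}\uc{X}=o(x^{M(d-w)}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(C1) and (C2) are identities between differential operators which hold on $\cW$.

The fields in (C3) generate an intermediate vertex algebra, with classical limit $\sA''$ and ordering map $\sm''$. The map $\sm''^{-1}\sm:\sA[\hbar]\to\sA''[\hbar]$ is differential. It extends to an automorphism of $\sA''_{\rm loc}[[\hbar]]$, where $\sA''_{\rm loc}$ is the \'etale $\sA$-algebra obtained by inverting the product of those $J_i-J_j$ for which $i,j$ are not both in the block. So $\sm^{-1}Y\in\sA''_{\rm loc}[[\hbar]]$, which gives (C3).

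For fields in $\cW$, (C4) is Lemma \ref{lem:ward}. After division by $x^{Md}$ it says that two differential operators take values in the ring of power series in $x^{-1/N}$, respectively in an ideal of that ring. The series $x^{-M/N}(y_i-y_j)$ are units, so the extensions have the same property.
\end{proof}

The maps in (C2) are formal versions of the reflection operators of \cite{MO19}. By (C3), $J(p):=J_1(\mathbf p)$ depends only on $p=(x,y_1)\in\Sigma\setminus\cR$. Modulo $\hbar^2$ there are no contractions, so correlators factorise and $\epsilon\partial-\uc{J}$ is a right factor of the operator with symbol $P^\hbar$. The first step of the WKB method gives
\begin{equation}\label{eq:wkb}
\uc{J(p)X}=\Big(y-\frac\epsilon2\,\frac{d\log P_y}{dx}\Big)\uc{X}+\hbar^2\cdot o(x^{-1}).
\end{equation}
The estimate at $x=\infty$ follows from (C4), because by homogeneity the coefficient of $\hbar^k$ in $\uc J$ is $O(x^{M(1/N-kw)})$.

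\begin{lemma}\label{lem:exact}
We have $J_1^s=J_j+\partial Z$ for some $j$, with $Z=\sum_{k\geq1}\hbar^kZ_k$. Here $Z_k\in\sA'$ for $k\geq2$, and $Z_1$ is a primitive of a closed rational one-form in $J_1,\dots,J_N$.
\end{lemma}

\begin{proof}
The residue of the field $J_1$ acts by zero on $\cH'$, hence so does that of $Y=J_1^s$. It sends $J_i$ to $\hbar^2\partial(\delta Y/\delta J_i)$, so the variational derivatives of $Y$ are constant. By the two gradings, the coefficient of $\hbar^k$ in $Y$ contains exactly $k$ derivatives. For $k\geq1$ its variational derivatives therefore vanish, and it is a total derivative by exactness of the variational complex.
\end{proof}

Let $p,q$ approach points of one fibre, ordered with $q$ first, and write $J(p)=J_j+\partial Z$. Then
\begin{equation}\label{eq:ope}
J(q)J(p)\sim\frac{\hbar^2\delta_{1j}}{(x_q-x_p)^2}+\hbar^2\frac{\partial}{\partial x_p}\sum_{k\geq0}\frac{(k+1)!}{(x_q-x_p)^{k+2}}\,\frac{\partial Z}{\partial(\partial^kJ_1)}(x_p),
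\end{equation}
with $Z=0$ if $j=1$.

\subsection{Periods and the recursion}
We next turn periods into operators, in the spirit of \cite{KS18}.

\begin{lemma}\label{lem:periods}
For each loop $\gamma$ in $\Sigma\setminus\cR$ there is a series $\hat\gamma=\oint_\gamma y\,dx+O(\hbar^2)$ of differential operators along the slices such that, for all $X$,
\begin{equation}\label{eq:hatgamma}
\hat\gamma\,\uc X=\oint_\gamma\uc{J(p)X}\,dx+\frac\epsilon2\oint_\gamma d\log P_y\cdot\uc X.
\end{equation}
The operators $\hat a_i=\hat\cA_i/2\pi\ii$ and $\hat b_i=\hat\cB_i$ satisfy $[\hat a_i,\hat a_j]=[\hat b_i,\hat b_j]=0$ and $[\hat b_i,\hat a_j]=\hbar^2\delta_{ij}$.
\end{lemma}

\begin{proof}
For $X\in\cW$ placed at $0$, let $\ell_\gamma(X)$ be the right hand side of \eqref{eq:hatgamma}. The field $J(p)$ has no residue at any other insertion. Hence $\oint_\gamma\uc{J(p)\mathbf U(x,y)X(0)}\,dx_p$ does not jump when $x$ crosses the image of $\gamma$, and it is holomorphic on $\C^*$. Comparing its expansions at $0$ and $\infty$, (C4) gives $\ell_\gamma(U_\alpha X)=c_\alpha\ell_\gamma(X)$ when $U_\alpha$ has weight $\leq w$. These modes stand on the left in ordered monomials. So $\ell_\gamma\sm$ kills the ideal generated by the corresponding $\bar U_\alpha-c_\alpha$, which is the ideal of the slice through $P^\hbar$. Thus $\ell_\gamma=\hat\gamma\ell$ with $\hat\gamma$ acting along slices. This proves \eqref{eq:hatgamma} for fields in $\cW$, and then in general by unique extension. The leading terms of $\hat\gamma$ come from \eqref{eq:wkb}.

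A commutator is the difference of the two iterated integrals of $\uc{J(p)J(q)X}$. It is a sum of local terms at the crossings of the images of the two loops. The last term of \eqref{eq:ope} is a mixed derivative in $x_p,x_q$ of a meromorphic function, so it does not contribute. The first contributes as $\hbar^2B$ does, and $\oint_{\cA_j}\oint_{\cB_i}B-\oint_{\cB_i}\oint_{\cA_j}B=2\pi\ii\delta_{ij}$.
\end{proof}

The map $f(a)\mapsto f(\hat a)1$ is a series $1+O(\hbar^2)$ of differential operators. Its inverse $\sN$ is the unique such series with $\sN1=1$ and $\sN\hat a_i=a_i\sN$. The commutation relations give
\begin{equation}\label{eq:N}
\sN\,\hat b_i=(\hbar^2\partial_i+\partial_i\cF)\,\sN,\qquad \cF=\sum_{g\in\frac12\Z_{\geq0}}\hbar^{2g}\cF_g,
\end{equation}
for a function $\cF$ defined locally on each slice up to a constant. We have $\partial_i\cF_0=\oint_{\cB_i}y\,dx$, and we may take $\cF_{1/2}=0$.

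\begin{definition}\label{def:RTR}
Put $\langle X\rangle=\sN\uc X$, and let $\langle\cdots\rangle^c$ denote cumulants. The multidifferentials and free energies of the \emph{refined topological recursion} are defined by
\begin{gather}
\langle J(p_1)\cdots J(p_n)\rangle^c\,dx_1\cdots dx_n=\sum_{g\in\frac12\Z}\hbar^{2g-2+2n}\omega_{g,n}(p_1,\dots,p_n),\\
F_g=\frac1{2-2g}\sum_{o\in\cR}\Res_{p=o}\Phi(p)\,\omega_{g,1}(p)\qquad(g>1),
\end{gather}
where $\Phi$ is a local primitive of $y\,dx$.
\end{definition}

Since $\sN$ acts along slices, (C1)--(C4) and \eqref{eq:wkb} hold for $\langle\cdots\rangle$ too. To see the recursion, write $W_{g,n}$ for the coefficient of $\hbar^{2g-2+2n}$ in the cumulant of any $n$ fields of the form $J_i(\mathbf p)$. For a list $I$ of $n$ such fields, let $\sP_{g,n}(x,y;I)$ be the coefficient of $\hbar^{2g+2n}$ in $\langle\mathbf U(x,y)\,I\rangle^c$. Expanding \eqref{eq:miura} gives the \emph{loop equation}
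\begin{equation}\label{eq:loop}
\sP_{g,n}(x,y;I)=-\sum_{i=1}^NW_{g,n+1}(J_i(\mathbf p),I)\prod_{j\neq i}(y-y_j)+{\rm Rec}_{g,n+1}\qquad(2g+n\geq1).
\end{equation}
Here ${\rm Rec}_{g,n+1}$ collects the terms which contain $\epsilon$, or in which at least two factors $J_j$ are not replaced by $y_j$. We show below that $W_{g,n}=0$ for $g<0$. So ${\rm Rec}_{g,n+1}$ involves only $W_{g',n'}$ with $2g'+n'\leq2g+n$.

The left hand side of \eqref{eq:loop} is rational in $x$. Its poles lie at the points of $I$, and the operator product expresses the polar parts through the same $W_{g',n'}$. For $(g,n)\neq(\frac12,0)$ it has weight $<1-w$ at infinity, so it is determined up to an element of $\cC$. This element is fixed by the vanishing of the $\cA$-periods in the variable of $J_1$, which follows from $\sN\hat a_i=a_i\sN$. Thus \eqref{eq:loop} is a recursion on $2g+n$.

\subsection{Properties of the recursion}

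\begin{theorem}\label{thm:RTR}
The $\omega_{g,n}$ are symmetric, depend only on $P$ and the span of the $\cA_i$ in $H_1(\overline\Sigma)$, and are homogeneous of weight $(2-2g-n)w$. Moreover:
\begin{enumerate}[label=\rm(R\arabic*)]
\item $\omega_{g,n}=0$ for $g<0$, and $\omega_{0,1}=y\,dx$, $\omega_{0,2}=B$, $\omega_{\frac12,1}=-\frac\Q2d\log P_y$.
\item For $2g-2+n>0$, $\omega_{g,n}$ has no residues and no $\cA$-periods. Its poles in $p_1$ lie in $\cR$ or at points $p\neq p_j$ with $x(p)=x(p_j)$.
\item For $n\geq1$, $\sum_{o\in\Sigma}\Res_{q=o}\Phi(q)\,\omega_{g,n+1}(q,\cdot)=(2-2g-n)\,\omega_{g,n}$.
\item For $n\geq1$, $\partial_i\omega_{g,n}=\oint_{\cB_i}\omega_{g,n+1}$. Also $\oint_{\cB_i}\omega_{g,1}$ equals $\partial_i\cF_g$ for $g\geq1$, and $\partial_iF_g$ for $g>1$.
\end{enumerate}
\end{theorem}

\begin{proof}
(R1) At a given order in $\hbar$, $\langle\cdots\rangle$ is a differential operator whose order is bounded independently of $n$. So only finitely many cumulants contribute at that order. Suppose $W_{g,n+1}\neq0$ with $g<0$. Take $2g+2n$ minimal and then $n$ maximal. Counting powers of $\hbar$, each term of ${\rm Rec}_{g,n+1}$ and of the polar parts of $\sP_{g,n}$ contains a factor of negative genus, with either a lower order or the same order and more arguments. So these terms vanish and $\sP_{g,n}\in\cC$. The $\cA$-periods force $\sP_{g,n}=0$, and \eqref{eq:loop} gives a contradiction. The formulas for $\omega_{0,1}$ and $\omega_{\frac12,1}$ are \eqref{eq:wkb}. By \eqref{eq:wkb}, \eqref{eq:ope} and \eqref{eq:loop}, $\omega_{0,2}$ has the poles and periods of $B$.

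(R2) Only the residues at $\cR$ remain to be checked, and by continuity we may assume simple ramification. With $\sigma$ the local involution, $J(p)+J(\sigma p)=J_1+J_2+\partial Z$. The correlators of $J_1+J_2$ are holomorphic by (C3). The monodromy of $Z$ is a constant multiple of $\hbar$, and so affects only $\omega_{\frac12,1}$. It follows that $\hat\gamma=0$ for a small loop around a point of $\cR$. By \eqref{eq:wkb}, a loop around a point at infinity gives a scalar which is constant on slices. So the choice of representatives of the cycles is irrelevant.

(R3) Let $\mathsf R$ be the operation of adding a field $J(q)$ to a cumulant and applying $\sum_{o\in\Sigma}\Res_{q=o}\Phi(q)\,dx_q$. It acts as a derivation on polynomials in the $W$'s. We show by induction that $\delta W_{g,n}:=\mathsf RW_{g,n}-(2-2g-n)W_{g,n}$ vanishes. For $(g,n)=(0,1)$ this follows from $\omega_{0,2}=B$.

Give $W_{g',n'}$ degree $2-2g'-n'$ and $y$ degree $1$. Then \eqref{eq:loop} and the formulas for its polar parts are homogeneous of degree $N-2g-n$. Put $\delta\sP=\mathsf R\sP_{g,n}-(N-2g-n-y\partial_y)\sP_{g,n}$. By induction,
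\[
\delta\sP=-\sum_i\delta W_{g,n+1}(J_i(\mathbf p),I)\prod_{j\neq i}(y-y_j).
\]
For $x$ near any given value, $\mathsf R$ is an integral over fixed contours. So $\delta\sP$ can have poles only at the points of $I$, and these cancel by induction. Thus $\delta\sP$ is a polynomial, and $\delta W_{g,n+1}(J(p),I)\,dx=\rho_{\delta\sP}$ is holomorphic on $\Sigma$.

The residues in $\mathsf R$ at points independent of $p$ give a form in $p$ with no $\cA$-periods and no pole at infinity. By \eqref{eq:ope}, a residue at $x_q=x_p$ gives the differential of a cumulant of $\sum_k\partial_x^ky(q)\cdot\partial Z/\partial(\partial^kJ_1)$. This cumulant is algebraic, and it is bounded at infinity by (C4), because $Z/\hbar$ has weight $0$. So this part is exact and has no pole at infinity. Hence $\rho_{\delta\sP}$ is holomorphic on $\overline\Sigma$ with no $\cA$-periods. It vanishes, so $\delta\sP=0$ and $\delta W_{g,n+1}=0$.

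(R4) The statements on $\omega_{g,n}$ and $\cF_g$ restate \eqref{eq:N}. Next,
\[
(2-2g)\,\partial_iF_g=\sum_{\cR}\Res\,\partial_i\Phi\cdot\omega_{g,1}+\oint_{p\in\cB_i}\sum_{\cR}\Res_q\Phi(q)\,\omega_{g,2}(q,p).
\]
The first term is $\oint_{\cB_i}\omega_{g,1}$ by the Riemann bilinear identity. The second is $(1-2g)\oint_{\cB_i}\omega_{g,1}$ by (R3), since the residues at $x_q=x_p$ are exact.
\end{proof}

\begin{proposition}[Reduction to the known cases]\label{prop:known}
If $\Q=0$ and the ramification is simple, Definition \ref{def:RTR} gives the Eynard-Orantin invariants. For $P=y^2-Q(x)$ it solves the refined loop equations of \cite{KO23,Os24a} with $\boldsymbol\mu=\boldsymbol\kappa=0$. In particular it agrees with \cite{KO23} on the Weber curve $y^2=x^2/4-t$.
\end{proposition}

\begin{proof}
If $\Q=0$ the $U_k$ are symmetric, so $J_1^s=J_j$ and there are no poles between distinct sheets. Property (C3) for $J_1+J_2$ and $J_1J_2$ gives the linear and quadratic loop equations. With (R2) these characterise the Eynard-Orantin differentials \cite{BS17}.

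If $P=y^2-Q(x)$, the only non-zero cumulants of $J_1+J_2$ with fields $J_i$ are $\langle(J_1+J_2)(x)J_i(x')\rangle^c=\hbar^2/(x-x')^2$. Eliminate $J_2$ from \eqref{eq:loop} and set $y=0$. For $2g+n\geq3$ the result is
\[
2\omega_{0,1}(p)\,\omega_{g,n+1}(p,I)+{\rm Rec}^{\Q}_{g,n+1}(p,I)=\Big(\sum_{j=1}^nd_{p_j}\frac{\omega_{g,n}(I)}{(x-x_j)\,dx_j}+f(x)\Big)dx^2,\qquad f\in\cC,
\]
with ${\rm Rec}^\Q$ as in \cite{KO23}. The three cases $2g+n=2$ are obtained in the same way. For the Weber curve $\cC=0$, and this is the form of the recursion derived in \cite[Appendix A]{KO23}.
\end{proof}

\begin{proposition}[Change of marking]\label{prop:fourier}
Let $\cF'$ correspond to the marking $(\cB_i,-\cA_i)$, and put $S=-(\partial_i\partial_j\cF_0)^{-1}$. For $g\geq1$, $\partial_i\cF'_g$ is the sum over stable graphs $\Gamma$ of genus $g$ with one leg $i$, weighted by $1/|{\rm Aut}\,\Gamma|$, in which a vertex of genus $h\in\frac12\Z_{\geq0}$ carries $\partial_{j_1}\cdots\partial_{j_n}\cF_h$ and an edge carries $S^{jk}$.
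\end{proposition}

\begin{proof}
The Hessian of $\cF_0$ is $2\pi\ii$ times the period matrix, so it is invertible. Define by formal stationary phase
\[
e^{\mathcal G(a')/\hbar^2}=\int e^{(\cF(a)-2\pi\ii\,a\cdot a')/\hbar^2}da,\qquad \mathsf Tf=e^{-\mathcal G/\hbar^2}\int f(a)\,e^{(\cF(a)-2\pi\ii\,a\cdot a')/\hbar^2}da.
\]
We have $\hat a'=\hat b/2\pi\ii$ and $\hat b'=-2\pi\ii\,\hat a$. Integration by parts gives $\mathsf T\sN\hat a'_i=a'_i\mathsf T\sN$, so $\sN'=\mathsf T\sN$. Differentiation under the integral gives $\mathsf T\sN\hat b'_i=(\hbar^2\partial_i'+\partial_i'\mathcal G)\mathsf T\sN$. Thus $d\cF'=d\mathcal G$. The claim is the derivative of the Feynman expansion of $\mathcal G$.
\end{proof}

\section{The cohomological field theory}\label{sec:CohFT}

\subsection{Periods of the fibres of $P$}
The Jacobi ring $\C[x,y]/(P_x,P_y)$ has dimension $r=(M-1)(N-1)$ and carries the residue pairing $\eta$. When the critical points $c_1,\dots,c_r$ are non-degenerate, $\eta(f,f')=\sum_s(ff'/\Hess P)(c_s)$.

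We use the existence of a homogeneous good basis of the Brieskorn lattice \cite{Sa83,Sa89}; see also \cite[Chapters 10, 11]{He02}. Pulled back from the miniversal unfolding of $P_\infty$, it is defined on all of $\cT$ by homogeneity. The precise statement is as follows. There are polynomials $\phi_1,\dots,\phi_r$ in $x,y$ and the coefficients of $P$, homogeneous of weights $1-w+\theta_\alpha$, with these properties. Let $\cE$ be their span, $\theta={\rm diag}(\theta_\alpha)$, and $\cE=\cE_-\oplus\cE_0\oplus\cE_+$ the decomposition by the sign of $\theta$.
\begin{enumerate}[label=\rm(S\arabic*)]
\item The $\phi_\alpha$ are a basis of the Jacobi ring, in which $\eta$ is constant and $\theta$ is skew-adjoint. The forms $\rho_{\phi_\alpha}$ are a basis of $H^1$ of each smooth fibre $P=u$.
\item Let $C_f$ be the matrix of multiplication by $f$. For each cycle in the fibre $P=u$ and each vector field $\partial$ on $\cT$, the period vector $\varpi=(\oint\rho_{\phi_\alpha})$ satisfies
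\[
(u-C_P)\,\partial_u\varpi=\theta\varpi,\qquad\partial\varpi=-C_{\partial P}\,\partial_u\varpi.
\]
\item The space $\cE_-\oplus\cE_+$ is identified with $H^1(\overline\Sigma)$, and on it $\langle f,\theta f'\rangle=c\,\eta(f,f')$ for a constant $c$, where $\langle f,f'\rangle=\frac1{2\pi\ii}\sum_i\big(\oint_{\cA_i}\rho_f\oint_{\cB_i}\rho_{f'}-\oint_{\cB_i}\rho_f\oint_{\cA_i}\rho_{f'}\big)$.
\end{enumerate}
Note that $\cE_-=\cC$. We identify $\cE$ with the Jacobi ring and let $\sX$ be multiplication by $\partial P/P$. By (S2), the Gauss-Manin connection on $H^1(\Sigma)$ is $\GM f=\partial f+\theta\sX f$, where $\partial$ acts on coordinates in the basis $\phi_\alpha$. Hence
\begin{equation}\label{eq:yukawa}
\partial_i\partial_j\partial_k\cF_0=\langle P_i,\GM_jP_k\rangle=c\sum_s\frac{P_iP_jP_k}{P\,\Hess P}(c_s).
\end{equation}
Take $i=j=k=1$ near a nodal curve with an adapted marking. The left hand side is asymptotic to $1/t$ and the sum to $-1/t$. Thus $c=-1$.

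Now let $P\notin\cD$ have non-degenerate critical points, with critical values $u_s$. For a polynomial $f$ let $\varpi_{f,s}(u)$ be $\frac1{2\pi}$ times the period of $\rho_f$ over the cycle in $P=u$ which vanishes at $c_s$. It is holomorphic at $u_s$, with value $(f/\sqrt{\Hess P})(c_s)$. Define $[f]\in\C^r[[z]]$ by
\begin{equation}\label{eq:bracket}
[f]_s(z)=(1+z\,u\partial_u)^{-1}\varpi_{f,s}(u)\big|_{u=u_s}.
\end{equation}
Equivalently, $[f]_s$ is the stationary phase expansion at $c_s$ of $\frac1{2\pi z}\int(P/u_s)^{1/z}f\,dx\,dy/P$. Let $\nabla$ act on the $s$th component as $\partial+z^{-1}\partial\log u_s$, and let $(\cdot,\cdot)$ be the standard bilinear form on $\C^r$.

\begin{lemma}\label{lem:twisted}
We have $z\nabla[P]=[\partial P]$, and for $f,f'\in\cE$,
\begin{equation}
z\nabla[f]=[\sX f]+z[\GM f],\qquad\big([f](z),[f'](-z)\big)=\eta\big((1+z\theta)^{-1}f,f'\big).
\end{equation}
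\end{lemma}

\begin{proof}
By the chain rule, $z\nabla[f]_s=\partial\log u_s\cdot\varpi_{f,s}(u_s)+z(1+zu\partial_u)^{-1}\partial\varpi_{f,s}|_{u=u_s}$. For $f=P$ insert $\partial\varpi_{P,s}=-u\partial_u\varpi_{\partial P,s}$. For $f=\phi_\alpha$ insert $\partial\varpi=-C(u\partial_u-\theta)\varpi$ with $C=C_{\partial P}C_P^{-1}$, which follows from (S2). This gives the first two formulas.

So the matrix $m=([\phi_\alpha]_s)$ satisfies $z\nabla m=C(1+z\theta)m$. As $C$ is self-adjoint and $\theta$ is skew-adjoint, $G=m(-z)^T\eta^{-1}(1+z\theta)m(z)$ satisfies $z\partial G_{ss'}+\partial\log(u_{s'}/u_s)\,G_{ss'}=0$. Hence $G$ is diagonal and locally constant. To compute $G_{ss}$, shift the constant term of $P$ so that $u_s\to0$. Then $[f]_s\to(f/\sqrt{\Hess P})(c_s)$, and $G_{ss}\to1$ by skewness of $\theta$. Thus $G=1$, which is equivalent to the last formula.
\end{proof}

\subsection{Definition}
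We now use the marking. Let $\cL\subset\cE_-\oplus\cE_+$ be the space of classes with no $\cA$-periods. It is a flat Lagrangian complement of $\cE_-$. For $f\in\cE$, let $Lf\in\cL$ be the element congruent to $\theta f$ modulo $\cE_-$. Put
\begin{equation}
\se(f)=[f]+z[Lf],\qquad v=[P],\qquad e_i=-\se(P_i)=-[P_i]=-z\nabla_iv.
\end{equation}

\begin{lemma}\label{lem:flat}
We have $(\se(f)(z),\se(f')(-z))=\eta(f,f')$. There is a connection $\nabla^0$ on $\cE$ with $z\nabla\se(f)=\se(\sX f)+z\,\se(\nabla^0f)$, and $\nabla^0_jP_i=0$.
\end{lemma}

\begin{proof}
Since $(L-\theta)f$ lies in the isotropic space $\cE_-$, Lemma \ref{lem:twisted} shows that the pairing equals $\eta(f,f')+z\{\eta((L-\theta)f,f')-\eta(f,Lf')\}$. The term in braces is $\eta(Lf,\theta^{-1}Lf')$, which vanishes by (S3) because $\cL$ is Lagrangian.

Put $\nabla^0=\GM+\sX L-L\sX$. By Lemma \ref{lem:twisted}, the second claim amounts to $L\nabla^0f=\GM Lf$. Both sides lie in $\cL$ and are congruent to $\theta\partial f+\theta\sX Lf$ modulo $\cE_-$, so they are equal. Finally $LP_i=0$. The class $\GM_jP_i$ lies in $\cL$ and is congruent to $\theta\sX P_i$, so it equals $L\sX P_i$.
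\end{proof}

Define the matrix $\Psi(z)$ by $\se(f)(z)=\Psi(z)\se(f)(0)$. Then $\Psi(z)\Psi(-z)^T=1$, so
\begin{equation}\label{eq:edge}
E(z,z')=\frac{1-\Psi(z)\Psi(z')^T}{z+z'}=\frac{1-\sum\eta^{\alpha\alpha'}\se(\phi_\alpha)(z)\otimes\se(\phi_{\alpha'})(z')}{z+z'}
\end{equation}
is a power series. For scalar series $\upsilon=\upsilon(0)\exp(-\sum_{m\geq1}\tau_mz^m)$ and $h_1,\dots,h_n$, define the \emph{vertex class}
\begin{equation}
\cV_g(\upsilon;h_1,\dots,h_n)=\upsilon(0)^{2-2g-n}\exp\Big(\sum_{m\geq1}\tau_m\kappa_m\Big)\prod_{j=1}^nh_j(\psi_j)\in H^*(\Mb_{g,n}).
\end{equation}

\begin{definition}\label{def:Omega}
For $h_1,\dots,h_n\in\C^r[[z]]$, the class $\Omega_{g,n}(h_1,\dots,h_n)$ is the sum over stable graphs $\Gamma$ of genus $g$ with $n$ legs, weighted by $1/|{\rm Aut}\,\Gamma|$, and over labellings of the vertices by $s\in\{1,\dots,r\}$, of the push-forward to $\Mb_{g,n}$ of the product of vertex classes. A vertex labelled $s$ has $\upsilon=v_s$. If the $j$th leg is attached to it, that leg carries the $s$th component of $h_j$. An edge joining labels $s,s'$ carries $E_{ss'}$.
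\end{definition}

On the vectors $\se(f)$ this is Givental's formula \cite{Gi01,PPZ} with $R=\Psi^{-1}$, so it defines a CohFT on $(\cE,\eta)$, in general without flat unit. The orientations of the vanishing cycles cancel out.

\subsection{Properties}
Let $\pi$ forget the last point. From $\kappa_m=\pi^*\kappa_m+\psi_{n+1}^m$ and the string equation we get
\begin{equation}\label{eq:vertex}
\pi_*\cV_g(\upsilon;h,-z\,\delta\upsilon)=\delta\,\cV_g(\upsilon;h),\qquad
\pi_*\cV_g(\upsilon;h,\upsilon)=\sum_j\cV_g\Big(\upsilon;\dots,\frac{h_j(z)-h_j(0)}z,\dots\Big),
\end{equation}
where $h=(h_1,\dots,h_n)$ and $\delta$ is any variation of $\upsilon$.

\begin{proposition}\label{prop:Omega}
The classes $\Omega_{g,n}$ have the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item $\Omega_{0,3}(e_i,e_j,e_k)=\partial_i\partial_j\partial_k\cF_0$.
\item $\partial_i\,\Omega_{g,n}(e_{j_1},\dots,e_{j_n})=\pi_*\Omega_{g,n+1}(e_{j_1},\dots,e_{j_n},e_i)$.
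\item For the marking $(\cB_i,-\cA_i)$ the edge series is $E+\sum S^{jk}e_j(z)\otimes e_k(z')$.
\item $\Omega_{g,n}(e_{j_1},\dots,e_{j_n})$ is homogeneous of weight $(2-2g-n)w$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) is \eqref{eq:yukawa}. For (iv), note that $v$ has weight $w$, while $e_i$ and $\Psi$ have weight $0$.

(ii) Put $D=-{\rm diag}(\partial_i\log u_s)$, so that $e_i=-z\partial_iv+Dv$. If the vertex carrying the last leg stays stable when this leg is removed, we apply \eqref{eq:vertex}. Otherwise it is a trivalent vertex of genus zero, which inserts $D$ into a leg or an edge. So the claim reduces to
\begin{align*}
\partial_ie_j(z)&=D\,\frac{e_j(z)-e_j(0)}z+E(z,0)De_j(0),\\
\partial_iE(z,z')&=D\,\frac{E(z,z')-E(0,z')}z+\frac{E(z,z')-E(z,0)}{z'}\,D+E(z,0)DE(0,z').
\end{align*}
Lemma \ref{lem:flat} gives $z\partial_ie_j=De_j-\Psi De_j(0)$ and $z\partial_i\Psi=D\Psi-\Psi D+z\Psi\mathsf K$ with $\mathsf K$ independent of $z$. The matrix $\mathsf K$ is antisymmetric because $\Psi(z)\Psi(-z)^T=1$. Both identities follow on substituting these into \eqref{eq:edge}.

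(iii) By (S3), $\oint_{\cB_k}\rho_{Lf}=\langle P_k,\theta f\rangle=-\eta(P_k,f)$. Also $\oint_{\cB_k}\rho_{P_j}=\partial_j\partial_k\cF_0$. So the new marking has $L'f=Lf-\sum S^{jk}\eta(P_k,f)P_j$. Insert this in \eqref{eq:edge} and use $\eta(P_j,P_k)=0$.
\end{proof}

The individual graphs are singular where critical points collide, but their sum is not. We prove this in Appendix \ref{app}.

\begin{lemma}\label{lem:caustic}
The classes $\Omega_{g,n}(e_{j_1},\dots,e_{j_n})$ extend holomorphically to all marked $P\in\cT\setminus\cD$.
\end{lemma}

\section{Degeneration to a nodal curve}\label{sec:gap}

Throughout this section $P$ is near a general point $P_0\in\cD$ and the marking is adapted. We call a quantity \emph{regular} if it extends holomorphically to $P_0$. Put $\cS(s)=\frac2s\sinh\frac s2$ and define
\begin{equation}
\sum_{g\in\Z_{\geq0}}\mathsf b_g\,s^{2g}=\frac1{\cS(\beta^{1/2}s)\,\cS(\beta^{-1/2}s)},\qquad\mathsf b_g=0\quad(g\notin\Z).
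\end{equation}

\subsection{The recursion}
We need two known facts about the Weber curve $y^2=x^2/4-t$ with $\boldsymbol\mu=0$, on which $y\sim\pm x/2$ at $\infty_\pm$. They follow from the variational formula and the formula $F_g=-(2g-3)!\,\mathsf b_g\,t^{2-2g}$ of \cite{Os24b,KO25}:
\begin{equation}\label{eq:weber}
\int_{\infty_-}^{\infty_+}\omega_{g,n+1}=\partial_t\omega_{g,n}\quad(n\geq1),\qquad\int_{\infty_-}^{\infty_+}\omega_{g,1}=(2g-2)!\,\mathsf b_g\,t^{1-2g}\quad(g\geq1).
\end{equation}
For $g=1$ the second is a direct computation, with value $-(2+\Q^2)/24t$.

\begin{proposition}\label{prop:gapR}
For $g\geq1$, $\partial_i\cF_g-\delta_{i1}(2g-2)!\,\mathsf b_g\,t^{1-2g}$ is regular.
\end{proposition}

The idea is that near the node our correlators are those of the Weber curve in a ``random potential'', as in blobbed topological recursion \cite{BS17}.

\begin{proof}
The $\cA$-cycles can be kept away from the node. So $\sN$ is regular, and so are the correlators at unramified points away from the node. This settles $i\neq1$.

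Order the two sheets of the neck first, and put $K=\frac12(J_1-J_2)$ and $T=K^2+\epsilon\partial K$. By (C3), the correlators of $J_1+J_2$ and of $T$ are holomorphic on a disc around $x(c_1)$, away from the other insertions. Up to regular terms, $\oint_{\cB_1}\omega_{g,1}$ is therefore the coefficient of $\hbar^{2g}$ in $\int_{\sigma p}^p\langle K\rangle\,dx$, where $p$ and $\sigma p$ are fixed points at the two ends of the neck.

There is a coordinate $\xi$ on the disc, holomorphic in $P$, with $\frac14(y_1-y_2)^2dx^2=(\xi^2/4-t)\,d\xi^2$ \cite{HM79}. We replace $K$ by $Kx'-\frac\epsilon2x''/x'$, where $'=d/d\xi$. This preserves the integral and the operator product $K(\xi)K(\xi')\sim\frac{\hbar^2}2(\xi-\xi')^{-2}$. It changes $T$ to $x'^2T$ plus a holomorphic function. From now on $y=\sqrt{\xi^2/4-t}\approx\xi/2$ on a fixed annulus $\Gamma$ on the sheet of $p$, and $\cA_1$ runs clockwise in $\Gamma$.

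Let $\sM_n$ be the normally ordered $n$-point function of $K-y$. It is symmetric and holomorphic on $\Gamma^n$, and $\sM_n\to0$ $\hbar$-adically as $n\to\infty$. Call any sequence with these properties a \emph{local solution} if the correlators computed from it by Wick's rule satisfy two linear conditions:
\begin{enumerate}[label=(\alph*)]
\item $\langle T(\xi)K(\xi_1)\cdots K(\xi_n)\rangle$ extends in $\xi$ to the disc enclosed by $\Gamma$, with poles only at the $\xi_j$;
\item inserting $\frac1{2\pi\ii}\oint_{\cA_1}K\,d\xi$ is multiplication by $t+\epsilon/2$.
\end{enumerate}
Our $\sM$ is a local solution, and so are the correlators $\langle\cdots\rangle_{\rm Web}$ of the Weber curve.

Let $\Pi$ be the projection to non-negative powers of $\xi$. We claim that a local solution is determined by the functions $\Pi^{\otimes n}\sM_n$. Suppose these vanish and $\sM\neq0$. Take the lowest order in $\hbar$ which occurs, and let $f\neq0$ be the coefficient of $\sM_n$ at this order, with $n$ maximal. In each variable, $yf$ has no negative powers by (a), and $f$ has no $\xi^{-1}$ term by (b). If such a function is killed by $\Pi$, then it is $O(\xi^{-2})$, so $yf=O(\xi^{-1})$ and $f=0$. Applying this to one variable at a time gives a contradiction.

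Next we construct local solutions. For $V$ holomorphic on a slightly larger disc, insert $\exp\big(\frac1{\pi\ii\hbar^2}\oint VK\,d\xi\big)$ in the Weber correlators, on a circle outside $\Gamma$, and normalise. By (R1), the result is a power series in $V$ and $\hbar$. Its part of degree $k$ in $V$ is a local solution, given by an integral against $V(\xi'_1)\cdots V(\xi_k')$. The normally ordered Weber cumulants of $K-y$ have only negative powers in each variable. Hence $\Pi^{\otimes n}$ sends the new $n$-point function to $\prod_jV'(\xi_j)$. In degree $k$, replace $\prod V(\xi'_j)$ by a symmetric holomorphic function $m_k$ with $\partial_{\xi_1}\cdots\partial_{\xi_k}m_k=\Pi^{\otimes k}\sM_k$. The $m_k$ can be chosen regular and tending to $0$ $\hbar$-adically. Summing over $k$ gives a local solution with the same projections as $\sM$, hence $\sM$ itself. In particular
\[
\langle K(\xi)\rangle=\langle K(\xi)\rangle_{\rm Web}+\sum_{k\geq1}\frac{(\pi\ii\hbar^2)^{-k}}{k!}\oint\!\cdots\!\oint\langle K(\xi)K(\xi_1')\cdots K(\xi'_k)\rangle^c_{\rm Web}\;m_k\,d\xi_1'\cdots d\xi_k'.
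\]

Continue this identity in $\xi$ through the neck and integrate from $\sigma p$ to $p$. The Weber cumulants of $K$ are the $\omega_{g,k+1}$, up to a multiple of $(\xi-\xi')^{-2}$ whose integral vanishes. Their integrals from $\infty_-$ to $\sigma p$ and from $p$ to $\infty_+$ are regular. By \eqref{eq:weber}, the terms with $k\geq1$ are therefore regular, and the first term has the stated pole.
\end{proof}

\subsection{The Hodge integrals}
Put $\chi_k(z)=1/(1+kz)$ and
\begin{equation}
H_g(k_1,\dots,k_n)=\int_{\Mb_{g,n}}\Lambda_\beta\,\cV_g(\chi_1;\chi_{k_1},\dots,\chi_{k_n}).
\end{equation}

\begin{lemma}\label{lem:hodge}
If $n\geq1$ and the $k_j$ are positive integers with $\sum k_j<2g-2+n$, then $H_g(k_1,\dots,k_n)=0$. For $n=0$ and $g\geq2$, $H_g(\varnothing)=(-1)^g(2g-3)!\,\mathsf b_g$.
\end{lemma}

The proof is in Appendix \ref{app}. At $\beta=1$ the second statement is the form of the Harer-Zagier formula found in \cite{GLN}. A refined Harer-Zagier formula is also proved in \cite[Appendix A]{BS24}.

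\begin{proposition}\label{prop:gapH}
For integer $g\geq1$, $\int_{\Mb_{g,1}}\Lambda_\beta\,\Omega_{g,1}(e_i)-\delta_{i1}(2g-2)!\,\mathsf b_g\,t^{1-2g}$ is regular.
\end{proposition}

\begin{proof}
The map $L$ and all series $[f]_s$ are regular, and $v_s(0)$ is a unit for $s\neq1$. So poles come only from vertices labelled $1$. We compute $u_1$-adically. Call a series \emph{small} if it has the form $\sum_{k\geq1}u_1^k\chi_k(z)\cdot(\text{regular})$.

If $\varpi_{f,1}(u)=\sum f_ku^k$, then $[f]_1=\sum_{k\geq0}f_ku_1^k\chi_k$ by \eqref{eq:bracket}. For $f\in\cL$ we have $f_0=0$, because $\cA_1$ is the vanishing cycle. Since $z\chi_k=(1-\chi_k)/k$, each $\se(f)_1$ is a regular constant plus a small series. Write
\[
\sum\eta^{\alpha\alpha'}\se(\phi_\alpha)_1(z)\,\se(\phi_{\alpha'})_s(z')=\sum_{k\geq0}u_1^k\chi_k(z)\,G_{k,s}(z').
\]
This equals $\delta_{1s}$ at $z=-z'$. Therefore
\[
E_{1s}(z,z')=\sum_{k\geq1}u_1^k\chi_k(z)\,\frac{k\,G_{k,s}(z')}{1-kz'}
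\]
is small in $z$. For $s=1$ write $G_{k,1}=\sum_{l\geq0}G^{kl}u_1^l\chi_l$. Modulo any power of $u_1$, the identity $\sum_ku_1^k\chi_k(z)G_{k,1}(-z)=1$ is one of rational functions. Its residue at $z=-1/k$ gives $G_{k,1}(1/k)=0$. Hence
\[
E_{11}(z,z')=\sum_{k,l\geq1}\frac{kl}{k+l}\,G^{kl}u_1^{k+l}\chi_k(z)\chi_l(z')
\]
is small in both variables.

Similarly $v_1=\sum_{k\geq1}kp_k\chi_k$, where $p_k=O(u_1^k)$ and
\[
\tau:=\sum_kp_k=\int_0^{u_1}\varpi_{1,1}(u)\,du=\pm\ii\,t
\]
by Stokes' theorem. The series $-z(v_1-\tau\chi_1)=\sum_{k\geq2}p_k(\chi_k-\chi_1)$ is small and $O(u_1^2)$. By \eqref{eq:vertex}, we may replace $v_1$ by $\tau\chi_1$ at the cost of extra legs carrying this series.

Now let $g\geq2$ and consider $\int\Lambda_\beta\Omega_{g,0}$. The class $\Lambda_\beta$ splits over the vertices. A vertex labelled $1$, of genus $h$ and with $n\geq1$ half-edges, contributes regular multiples of
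\[
\tau^{2-2h-n}\,u_1^{k_1+\dots+k_n}H_h(k_1,\dots,k_n),\qquad k_j\geq1.
\]
These are regular by Lemma \ref{lem:hodge}. The only remaining term is a single vertex with no half-edges. It equals $\tau^{2-2g}H_g(\varnothing)=-(2g-3)!\,\mathsf b_g\,t^{2-2g}$. Proposition \ref{prop:Omega}(ii) gives the claim.

For $g=1$ there are two graphs. Using $e_i=-z\partial_iv+Dv$, they give
\begin{equation}\label{eq:genus1}
\int_{\Mb_{1,1}}\Lambda_\beta\,\Omega_{1,1}(e_i)=-\sum_s\Big(\frac{\partial_i\log v_s(0)}{24}+\Big(\frac{1+\Q^2}{24}+\frac{E_{ss}(0,0)}2\Big)\partial_i\log u_s\Big).
\end{equation}
Since $E_{11}=O(u_1^2)$, the singular part is $-\frac{2+\Q^2}{24}\partial_i\log t=\delta_{i1}\mathsf b_1/t$.
\end{proof}

\section{The main theorem and its consequences}

\subsection{Proof of Theorem \ref{thm:main}}
Set $\Omega_{g,n}=0$ for $g\notin\Z$. By (R4), the left hand side of \eqref{eq:mainn} is $\partial_{i_1}\cdots\partial_{i_n}\cF_g$. So \eqref{eq:mainn} holds for $g=0$ by Proposition \ref{prop:Omega}(i),(ii), and for $g=\frac12$ because $\cF_{1/2}=0$. Let $g\geq1$, and assume it holds in lower genus for all markings. By Proposition \ref{prop:Omega}(ii) it suffices to show that the following one-form along the slices vanishes:
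\[
\Delta=\sum_i\Big(\partial_i\cF_g-\int_{\Mb_{g,1}}\Lambda_\beta\,\Omega_{g,1}(e_i)\Big)da_i.
\]

First, $\Delta$ does not depend on the marking. The symplectic group is generated by the elements fixing all $\cA_i$, which change neither term, and by $(\cA_i,\cB_i)\mapsto(\cB_i,-\cA_i)$. Under the latter, the first term is replaced by the graph sum of Proposition \ref{prop:fourier}. By Proposition \ref{prop:Omega}(iii) and the splitting of $\Lambda_\beta$, the second is replaced by the same graph sum with vertices $\int\Lambda_\beta\Omega_{h,n}(e_{j_1},\dots,e_{j_n})$. In a stable graph with one leg and at least one edge, every vertex has genus $h<g$. These graphs cancel by induction.

So for each monomial $f\in\cC$, viewed as a constant vector field, $\Delta(f)$ is a single-valued function. It is holomorphic on $\cT\setminus\cD$ by Lemma \ref{lem:caustic}, and at a general point of $\cD$ by Propositions \ref{prop:gapR} and \ref{prop:gapH}. By Hartogs' theorem it is entire. It is homogeneous of weight $(2-2g)w-(1-{\rm wt}f)<0$, whereas all coordinates on $\cT$ have positive weight. Hence $\Delta=0$, and \eqref{eq:mainn} follows.

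Finally let $g>1$. By (R4) and Proposition \ref{prop:Omega}(ii), the function $G=F_g-\int\Lambda_\beta\Omega_{g,0}$ of a marked curve is locally constant along slices. In particular it is locally independent of the constant term of $P$. Let $\cT_0\subset\cT$ consist of the polynomials with no constant term. For $P\in\cT_0$ and large real $u$, the curve $P+u=0$ is smooth, and these curves form a family over a contractible base. Each marking of this family turns $G$ into an entire function on $\cT_0$ of weight $(2-2g)w<0$, which must vanish. Every marked curve is connected to this family by moving its constant term. Hence $G=0$.\qed

\subsection{Symplectic invariance}
\begin{proof}[Proof of Corollary \ref{cor:swap}]
Write $P^\vee=C\cdot P\circ\varphi$, with $\varphi(x,y)=(-y,x)$ and $C$ a constant. It is of type $(N,M)$, and $\varphi$ preserves $dx\wedge dy$. So $C\,\phi_\alpha\circ\varphi$ is a good basis for $P^\vee$, and the series \eqref{eq:bracket} of $Cf\circ\varphi$ for $P^\vee$ equals that of $f$ for $P$. Thus $v$, $e_i$ and $E$ are the same for both polynomials. Apply Theorem \ref{thm:main} to each, and use continuity for degenerate critical points.
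\end{proof}

The same proof applies to the periods \eqref{eq:mainn}, and to any weighted homogeneous automorphism $\varphi$ of Jacobian $1$ for which $P\circ\varphi$ is again a multiple of a polynomial of type $(M,N)$.

\subsection{The unrefined and Nekrasov-Shatashvili limits}
\begin{proof}[Proof of Corollary \ref{cor:limits}]
The class $\Lambda_\beta$ is a Laurent polynomial in $\beta$, invariant under $\beta\mapsto1/\beta$, and so a polynomial in $\Q^2$. It equals $\Lambda(1)$ at $\beta=1$. As $\beta\to\infty$ its leading term is $\beta^g\lambda_g\Lambda(1)\Lambda(-1)$, which is $\beta^g\lambda_g$ by Mumford's relation.
\end{proof}

Since $\lambda_g$ vanishes on strata whose graph has a loop, the Nekrasov-Shatashvili free energy is a sum over trees. For $N=2$, the top coefficients $[\Q^{2g}]\,\omega_{g,1}$ form the WKB solution of a quantum curve \cite{Os24a}. Its quantum $\cB$-periods are therefore the integrals $\int_{\Mb_{g,1}}\lambda_g\,\Omega_{g,1}(e_i)$.

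\appendix
\section{Proofs of lemmas}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:ward}]
Fix $P$. Call $U_\alpha$ \emph{low} if it has weight $\leq w$. The only low mode with $j<0$ is the residue of $U_1$, which is zero. Put $\cI=\sum_{\alpha\ \rm low}(U_\alpha-c_\alpha)\cW$. Note that a commutator of modes is $\hbar^2$ times a combination of modes of fields in $\cW$.

We first show that each mode $Z$ of weight $\leq w$ acts modulo $\cI$ as a scalar. The scalar is $0$ in negative weight. In weight zero it is the value of the classical limit of $Z$ at $P_\infty$. This is clear for the generators, and we use induction on the degree. A mode of a normally ordered product, applied to a vector, is a finite sum of terms $Z_1Z_2$ of total weight $\leq w$. If $Z_1$ has negative weight, the term maps into $\cI$. If $Z_2$ has negative weight, we commute the factors; the commutator divided by $\hbar^2$ has negative weight and lower degree, so the term again maps into $\cI$. In the finitely many remaining terms both weights lie in $[0,w]$, and we apply the induction hypothesis to $Z_1$ and then to $Z_2$.

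For low $\alpha,\alpha'$, the operator $\hbar^{-2}[U_\alpha,U_{\alpha'}]$ has weight $\leq0$. It has weight $0$ only if both modes have weight $w$. Its scalar is then, up to sign, $\sum_i\Res\frac{\delta\bar U_\alpha}{\delta J_i}\,d\frac{\delta\bar U_{\alpha'}}{\delta J_i}$ evaluated on the roots of $P_\infty$. There the variational derivatives are monomials in $x$ of weight $0$, hence constants, so the scalar vanishes. Thus $[U_\alpha,U_{\alpha'}]\cW\subset\hbar^2\cI$ in all cases.

Use the basis of ordered monomials in which each low $U_\alpha$ is replaced by $U_\alpha-c_\alpha$. The map $\ell$ kills every basis vector containing a low factor. Multiply a basis vector by a low factor and move this factor to its place. The result is such a basis vector plus an element of $\hbar^2\cI$. So $\ell(\cI)\subset\hbar^2\ell(\cI)$, and $\ell(\cI)=0$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:caustic}]
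We reduce to the $A_2$ singularity, as is done for ancestor potentials in \cite{Mi14}. Outside a subset of codimension two in $\cT$, all critical points have type $A_1$ or $A_2$. If $M$ or $N$ is $2$ this follows by completing the square. Otherwise the $2$-jet of $P$ at a point can be chosen freely. The pairs $(P,c)$ with $c$ a degenerate critical point then form an irreducible variety of dimension $\dim\cT-1$, whose general member has type $A_2$. By Hartogs' theorem we may assume that only these types occur.

Near a point of type $A_2$ choose coordinates with $-\log P=\Phi_0+\xi^3/3-q\xi+\zeta^2/2$, where $\Phi_0$ and $q$ are holomorphic on $\cT$. Let $\varepsilon_0,\varepsilon_1$ be the stationary phase expansions, normalised as after \eqref{eq:bracket}, of $d\xi\,d\zeta$ and $\xi\,d\xi\,d\zeta$ at the two nearby critical points. They have constant pairing. The graph sum with $v=\varepsilon_0$, and with edges and legs built from $\varepsilon_0,\varepsilon_1$, is up to rescaling the shifted Witten $3$-spin class. It is polynomial in $q$ \cite{PPZ}. At a point of type $A_1$ put $\varepsilon_0=1$. Let $E^0$ be the direct sum of these model edge series.

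Integration by parts writes each $[f]$ as a combination of the $\varepsilon$'s with \emph{good} coefficients, meaning power series in $z$ which are holomorphic in $P$. So $(z+z')(E-E^0)$ is a good combination of the products $\varepsilon(z)\otimes\varepsilon'(z')$. Its coefficients vanish at $z'=-z$, so $E-E^0$ is a good combination too. Thus $\Omega$ is a finite sum of graphs with good coefficients, whose vertices are graph sums with edge series $E^0$, legs $\varepsilon$, and the given $v$.

It remains to treat these. In each block let $v^0=C\varepsilon_0$, where $C$ is the constant term of the coefficient of $\varepsilon_0$ in $v$. It is a unit. Put $v^\sigma=v^0+\sigma(v-v^0)$. For small $q\neq0$ and $|\sigma|<2$, no component of $v^\sigma(0)$ vanishes, so the graph sum for $v^\sigma$ is holomorphic there. By \eqref{eq:vertex}, its Taylor coefficients at $\sigma=0$ are push-forwards of model classes with extra legs $-z(v-v^0)$. These extend across $q=0$. By the maximum principle the Taylor series converges uniformly near $q=0$ at $\sigma=1$, so its sum extends too.
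\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hodge}]
Both claims are Laurent polynomial in $\beta$, so we may take $\beta$ irrational. Put $\alpha_0=1/(1-\beta)$ and $\alpha_1=1-\alpha_0$. Then $1/\alpha_0=-\beta^{1/2}\Q$, $1/\alpha_1=\beta^{-1/2}\Q$ and $\alpha_0\alpha_1=-\Q^{-2}$. Let $\tilde\omega_{g,n}$ be the differentials of the \emph{unrefined} recursion on $\mathbb P^1$ with coordinate $y$ and
\[
x=x_0+x_1,\qquad x_0=-\alpha_0\log y,\quad x_1=-\alpha_1\log(1-y),\qquad\tilde\omega_{0,1}=y\,dx.
\]
We compare two formulas for them.

There is one ramification point, $y=\alpha_0$, where $x''=1/\alpha_0\alpha_1$. Put $\zeta=1/(y-\alpha_0)$. By \cite{Ey14,DOSS}, $\tilde\omega_{g,n}$ is given by a graph sum of rank one, in which $\Psi$ and $v$ are proportional to the expansions of
\[
\int e^{-x/z}\zeta\,dx={\rm B}\Big(\frac{\alpha_0}z,\frac{\alpha_1}z\Big),\qquad\int e^{-x/z}dy=\frac{\alpha_0\alpha_1}{1+z}\,{\rm B}\Big(\frac{\alpha_0}z,\frac{\alpha_1}z\Big).
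\]
By the formulas of Stirling and Mumford, the Beta function produces the class $\Lambda(1)\Lambda(-1/\alpha_0)\Lambda(-1/\alpha_1)=\Lambda_\beta$. The result is
\begin{equation}\label{eq:doss}
\tilde\omega_{g,n}=(\alpha_0\alpha_1)^{1-g}\sum_{d_1,\dots,d_n\geq0}\int_{\Mb_{g,n}}\Lambda_\beta\,\cV_g(\chi_1;z^{d_1},\dots,z^{d_n})\ \prod_jd\big((-\partial_x)^{d_j}\zeta(y_j)\big).
\end{equation}
At $y=\infty$ use the coordinate $X=y^{-1}(1-1/y)^{-\alpha_1}$, a multiple of $e^x$. Then $\zeta=\sum_{k\geq1}\zeta_kX^k$ with $\zeta_k=(-1)^{k-1}\binom{k\alpha_1-1}{k-1}\neq0$. So
\begin{equation}\label{eq:expand}
\tilde\omega_{g,n}=(\alpha_0\alpha_1)^{1-g}\sum_{k_j\geq1}H_g(k_1,\dots,k_n)\prod_j\zeta_{k_j}\,d(X_j^{k_j}).
\end{equation}

On the other hand, put $\hat x_i=\cS(\hbar\partial_y/\alpha_i)^{-1}x_i$ and $\hat x=\hat x_0+\hat x_1$. In our sign convention, \cite[Proposition 3.1]{ABDKS} states that $\tilde\omega_{g,n}$ is the coefficient of $\hbar^{2g-2+n}$ in
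\begin{equation}\label{eq:swap}
\prod_{j=1}^n\Big(\sum_{m\geq0}\big(d_j\tfrac1{dx(y_j)}\big)^m[\nu_j^m]\,e^{-\nu_j(\cS(\nu_j\hbar\partial_y)\hat x-x)(y_j)}\Big)\sum_{n\text{-cycles }s}\frac{(-1)^{n-1}\,dy_1\cdots dy_n}{\prod_j\big(y_j-y_{s(j)}+\frac\hbar2(\nu_j+\nu_{s(j)})\big)}.
\end{equation}
Let all $y_j$ tend to infinity at the same rate. In \eqref{eq:swap} each power of $\hbar$ comes with a power of $1/y$, and $d\frac1{dx}$ does not increase the order of growth. So \eqref{eq:expand} has no terms of total degree less than $2g-2+n$. This is the first claim.

Now let $n=1$, and let $\Theta$ be the primitive of $\sum_{g\geq1}\hbar^{2g}\tilde\omega_{g,1}$ vanishing at infinity. The vector field $\partial_x$ vanishes at $y=0$. So by \eqref{eq:doss} the coefficient of $\hbar^{2g}$ in $\Res_{y=0}\Theta\,dx$ is $(\alpha_0\alpha_1)^{1-g}H_g(0)$. Put $\varrho_i=\hat x_i-x_i$ and $\varrho=\varrho_0+\varrho_1$. By \eqref{eq:swap},
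\[
\Theta\,dx=-\Big(\int_\infty^y\varrho\,dy\Big)dx+\tfrac12\varrho^2\,dy+d(\text{rational}).
\]
Its residue at $0$ is $\Res_{y=0}\varrho_0\hat x_1\,dy+\alpha_0\int_\infty^0\varrho_1\,dy$. We have $\Res_{y=0}f\,\partial_y^{2j}\log y\,dy=-f^{(2j-1)}(0)$ for $j\geq1$. So the coefficient of $\hbar^{2g}$ is
\[
\alpha_0\alpha_1(2g-2)!\,[s^{2g}]\frac1{\cS(s/\alpha_0)\,\cS(s/\alpha_1)}=\alpha_0\alpha_1(2g-2)!\,\Q^{2g}\,\mathsf b_g.
\]
Hence $H_g(0)=(-1)^g(2g-2)!\,\mathsf b_g$. Finally $\chi_0=\chi_1+z\chi_1$, so \eqref{eq:vertex} gives $H_g(0)=(2g-2)H_g(\varnothing)$ for $g\geq2$.
\end{proof}

\end{document}
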